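\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Pfaffian bundles and K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A net of skew forms on a vector space $W$ of dimension $2d$ gives rise to two geometrical objects. One is a rank two bundle $E$ on the Pfaffian curve $C\subset\PP^2$. Hitchin \cite{Hit} studied this bundle for harmonic curves, and showed that for cubics its splitting is governed by the Mukai--Umemura threefold, a variety of isotropic subspaces. The other is the Fano variety $X\subset G(2,W)$ of planes which are isotropic for the net. We shall prove that, when $C$ is smooth and $d$ is large, {\it $X$ has a K\"ahler--Einstein metric if and only if $E$ is polystable} (Theorem \ref{bundle}).

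The model for such a statement is the Mukai--Umemura threefold itself. Tian \cite{Ti} found deformations of it with no K\"ahler--Einstein metric. Donaldson \cite{Don} proved that the threefold does have one, and predicted that in its deformation family the answer is given by the geometric invariant theory of the net; see \cite{KLPZ} for recent work. Our main result, Theorem \ref{main}, is the corresponding statement for isotropic planes and any fixed number $k\ge3$ of forms: {\it for large $d$, a codimension $k$ linear section of $G(2,2d)$ is K-semistable, or K-polystable, exactly when its system of skew forms is semistable, or polystable. Moreover every K-semistable degeneration of smooth linear sections is again a linear section.}

We follow the moduli continuity method, which gave theorems of this type for del Pezzo surfaces \cite{MM},\cite{OSS}, intersections of two quadrics \cite{SS} and cubic threefolds \cite{LX}. There the limits are identified through lower bounds on local volumes, and such bounds are too weak here. Instead we degenerate the universal bundle. We show that the frame bundle of the limit compactifies to a Fano variety which is almost K-semistable, and then count degrees to find its equations. The argument needs $d$ to be large, so it does not reach Hitchin's case $d=3$.

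\section{Isotropic planes}

Fix $k\ge3$ and let $\dim W=N=2d$. Throughout, $N$ is sufficiently large in terms of $k$. On the Grassmannian $G(2,W)$ let $\cV$ be the dual of the universal bundle and $L=\Lambda^2\cV$. A $k$-dimensional subspace $A\subset\Lambda^2W^*$ cuts out a scheme $X_A\subset G(2,W)$, whose expected dimension and index are
$$n=2N-4-k,\qquad \iota=N-k.$$
We call $A$ semistable or polystable if it is so for the action of $SL(W)$ on $G(k,\Lambda^2W^*)$. The frame bundle of $\cV$ over $X_A$ is the set of linearly independent pairs in the cone
$$Y_A=\{(x,y)\in W\oplus W:\ \omega(x,y)=0\hbox{ for all }\omega\in A\}.$$
A {\it Fano variety} will mean a klt projective variety with ample anticanonical divisor. When we say that $X_A$ is smooth, Fano or K-semistable, it is understood to have dimension $n$.

\begin{prp}\label{rank}
If every non-zero form in $A$ has rank greater than $4k^2+k$, then $Y_A$ is an irreducible complete intersection with canonical singularities, and $X_A$ is a Fano variety with $K^{-1}=L^{\iota}$. This is the case if $X_A$ is smooth or $A$ is semistable.
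\end{prp}
\begin{prf}
Let $\omega_1,\dots,\omega_k$ be a basis of $A$. There are $k$ pairs $x_j,y_j$, mutually orthogonal for all the forms, with $\omega_i(x_j,y_j)=\delta_{ij}$. Indeed, on the orthogonal space of the pairs already chosen each non-zero form still has rank greater than $k$, so a general $x_j$ lies in no kernel and we can solve for $y_j$. Rescaling a complement to these vectors degenerates $Y_A$ to the product of a vector space with $k$ quadric cones of rank four. This is a complete intersection with canonical singularities, and hence so is $Y_A$. A normal cone is irreducible.

If $X_A$ is smooth, the kernel of a non-zero $\omega\in A$ contains no plane of $X_A$, and so has dimension at most $k+1$. If $A$ is semistable and $\omega$ has rank $r$, give weight $1$ to the $r$ linear forms which it involves and weight $0$ to the others. The Hilbert--Mumford criterion gives $2\le 2kr/N$.
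\end{prf}

Let $S^\lambda$ be the irreducible representation of $SL(2,\C)$ of dimension $\lambda+1$, and let $m(p,\lambda)$ be its multiplicity in the degree $p$ part of $\C[Y_A]$, where $p=\lambda+2a$. For $\C[W\oplus W]$ the multiplicity is
$$\frac{\lambda+1}{N-1}\binom{a+\lambda+N-1}{N-2}\binom{a+N-2}{N-2},$$
and for the complete intersection we take $k$ differences in $a$. So $m(p,\lambda)/(\lambda+1)$ is a polynomial whose leading part is a constant times $\partial_p^k(p^2-\lambda^2)^{N-2}$. Fix the numbers
$$r_0=8(k+2)^2,\qquad \sigma=8r_0,$$
and put $h_l=h^0(X_A,K^{-l})=m(2\iota l,0)$. Then, uniformly for $0\le j,\lambda\le\sigma l$ of the same parity,
\begin{equation}\label{mult}
m(2\iota l-j,\lambda)=(\lambda+1)\,h_l\exp(-j/l)\,(1+o(1)).
\end{equation}
Here and below $o(1)$ tends to zero when first $l\to\infty$, through sufficiently divisible integers, and then $N\to\infty$. For $j=0$ this says that $\cV$ has nearly as many twisted sections as a projectively flat bundle. It is the basis of what follows.

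\section{Stability thresholds}

Let $v$ be a divisorial valuation over a Fano variety $X$, with log discrepancy $a(v)$. For a subspace $V_l\subset H^0(X,K^{-l})$, let $S(V_l;v)$ be the largest mean value of $v/l$ on a basis. For a graded subalgebra $V=\bigoplus V_l$ which defines a birational map, these numbers have a limit $S(V;v)$. Moreover, given $\epsilon>0$, for large $l$ we have $S(V_l;v)\le(1+\epsilon)S(V;v)$ for all $v$ \cite{BJ}. For the full anticanonical ring we write $S(v)$, and $\delta(X)=\inf a(v)/S(v)$.

The variety is K-semistable if and only if $\delta(X)\ge1$. It is K-polystable if and only if it has a K\"ahler--Einstein metric \cite{CDS},\cite{LXZ}. The book \cite{Xu} is a general reference. We shall use the following theorems, in which all families are $\Q$-Gorenstein.
\begin{itemize}
\item[(A)] In a family of Fano varieties, $\min(1,\delta)$ is constructible and lower semicontinuous. A family of K-semistable Fano varieties over a punctured curve has, after a base change, a K-polystable limit \cite{Xu}.
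\item[(B)] If $\delta(X)<1$, there is a test configuration with negative Futaki invariant whose central fibre $X_0$ is Fano and has $\delta(X_0)=\delta(X)$ \cite{BLZ},\cite{LXZ}.
\item[(C)] Let an algebraic group act on $X$ and preserve $V_l$. If $\inf a(v)/S(V_l;v)<1$, then the infimum may be taken over invariant valuations \cite{Zh}. Consequently, if $V$ is invariant, $\theta\ge1$ and $S(V;v)\le\theta a(v)$ for all invariant $v$, then this holds for all $v$.
\item[(D)] Let $0\to\Omega\to J\to\cO\to0$ be the extension defined by $c_1$ on the smooth locus of $X$. Measure degrees with the anticanonical polarization, scaled so that $\deg K^{-1}=\dim X+1$. Then every subsheaf of $J$ has slope at most $-\min(1,\delta(X))$. This is the dual form of \cite[Theorem A.4]{HI}; the K\"ahler--Einstein case is in \cite{DGP}.
\item[(E)] If two families of Fano varieties over a curve agree away from one point, and the first is K-semistable there, then the degree of its CM line bundle is at most that of the second \cite{Hat}.
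\end{itemize}

\section{A special system of forms}

The continuity method needs a starting point, and an approximate one will be enough.

\begin{prp}\label{start}
For general $A$ we have $\delta(X_A)\ge1-O(N^{-2})$.
\end{prp}
\begin{prf}
Write $W=W_1\oplus\dots\oplus W_k$, with even dimensions $N_j\ge N/k-2$, and let $\omega_j$ be a symplectic form on $W_j$. By (A) it suffices to treat the Fano variety $X$ defined by these $k$ forms. By (C) we need only consider a valuation $v$ invariant under $\prod Sp(W_j)$. Let $\mathfrak b_j$ be the base ideal of $\Lambda^2W_j^*$ on the Grassmannian, and put $\pi_j=v(\mathfrak b_j)$ and $\Pi=\sum\pi_j$.

Suppose that $\mathfrak a$ is a product of rational powers of $\prod GL(W_j)$-invariant ideals and that $(G(2,W),\mathfrak a)$ is log canonical. Then
\begin{equation}\label{bert}
v(\mathfrak a)\le a(v)+\Pi.
\end{equation}
For on a log resolution of $\mathfrak a$ and the $\mathfrak b_j$, general members of the moving parts of the systems $\Lambda^2W_j^*$ are transverse to all the strata, and adjunction gives (\ref{bert}) for their intersection. All general choices are equivalent to $X$ under the group.

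The $2\times2$ minors of a generic $2\times N_j$ matrix have log canonical threshold $N_j-1$. So we may take $\mathfrak a=\prod\mathfrak b_j^{N_j-1}$, which gives
\begin{equation}\label{Pi}
\Pi\le \frac{k\,a(v)}{N-4k}.
\end{equation}

Next, the coordinate ring of the Grassmannian is $\bigoplus_\mu(\bigotimes_j S_{\mu_j}W_j^*)\otimes I_\mu$. Here each $\mu_j$ is a partition with at most two parts, and $I_\mu$ is the space of $SL(2,\C)$-invariants in $\bigotimes_jS_{\mu_j}\C^2$. Restriction to $X$ replaces $S_{\mu_j}W_j^*$ by its quotient by $\omega_jS_{\mu_j-(1,1)}W_j^*$, the irreducible symplectic representation of the same highest weight. Thus $v$ defines a filtration on each $I_\mu$. Multiplying highest weight vectors shows that adding $(1,1)$ to $\mu_j$ shifts this filtration by $\pi_j$.

Choose bases of the $I_\mu$ adapted to the filtrations. They decompose the sections of $L^{Nl}$ on the Grassmannian into irreducible linear systems. Let $\mathfrak a$ be the product of their base ideals, each with exponent its dimension divided by $l\,h^0(L^{Nl})$. The Grassmannian is homogeneous, so by (C) the pair is log canonical. By the shifting property, $v(\mathfrak a)$ is the normalized mean weight in degree $Nl$ of a polynomial ring over the coordinate ring of $X$, with $k$ variables of weights $\pi_j$. Letting $l\to\infty$ in (\ref{bert}) we get
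$$\frac{N}{2N-3}\left(\frac{n+1}{\iota}S(v)+\Pi\right)\le a(v)+\Pi,$$
which rearranges to
$$S(v)\le a(v)+\frac{\iota(N-3)}{N(n+1)}\left(\Pi-\frac{k\,a(v)}{N-k}\right).$$
The result follows from (\ref{Pi}).
\end{prf}

\section{Degenerations}\label{degen}

In this section and the next two, $\cX\to T$ is a family of Fano varieties over a smooth curve, which away from $0\in T$ is a family of smooth linear sections $X_{A_t}$. We shrink $T$ whenever necessary, and assume that the central fibre satisfies
\begin{equation}\label{hyp}
\delta(X_0)\ge\delta:=1-\frac1{10N}.
\end{equation}
Our aim is to show that $X_0$ is a linear section.

\subsection{The limiting bundle}

The bundle $\cV$ is stable on $X_{A_t}$, since $L$ generates the Picard group and $\cV^*$ has no sections. By Langton's theorem \cite[2.B]{HL} it extends to a bundle on $\cX$ minus a subset of codimension at least two in $X_0$, so that its restriction to the remaining open set $X^\circ\subset X_0$ is slope semistable. We take $X^\circ$ to be smooth. Since $X_0$ is a principal divisor, we still have $K^{-1}\cong L^\iota$.

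The frames of $\cV$ modulo scalars form a principal bundle $\cP$ with group $G=PGL(2,\C)\cong SO(3,\C)$. Let $P\to X^\circ$ be its central fibre. The invariant volume form on $G$ identifies the canonical bundle of $\cP$ with the pull-back of $K$.

Take the polynomials on the cones $Y_{A_t}$, with coefficients rational in $t$, which are regular along the frame bundle of $X^\circ$, and restrict them to it. In each degree this is the reduction of a lattice. We therefore obtain a graded algebra of functions
$$B=\bigoplus M_{p,\lambda}\otimes S^\lambda,\qquad M_{p,\lambda}\subset H^0(X^\circ,S^\lambda\cV\otimes L^{(p-\lambda)/2}),\qquad \dim M_{p,\lambda}=m(p,\lambda).$$
After a $t$-dependent change of basis in $W$, we may assume that the lattice in degree one is spanned by $W^*$, so $M_{1,1}=W^*$. Let $A_0$ be the limit of $A_t$ in this basis. The sections $W^*$ then map the frame bundle of $X^\circ$ to $Y_{A_0}$.

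We shall work with the subalgebra $V=\bigoplus V_l$, where
$$V_l=\bigoplus_{\lambda\le\sigma l}M_{2\iota l,\lambda}\otimes S^\lambda\subset H^0(P,K^{-l}).$$
Its invariant part is the anticanonical ring $R=\bigoplus R_l$ of $X_0$.

\subsection{Leading terms}\label{lead}

For even $\lambda$ the bundle $\cS^\lambda=S^\lambda\cV\otimes L^{-\lambda/2}$ has a nondegenerate symmetric inner product. If $s,s'\in M_{2\iota l,\lambda}$, then $(s,s')\in R_{2l}$ is a linear combination of products of their components.

We bound sections as in the estimate of Le Potier and Simpson \cite[3.3]{HL}. General divisors of a high power $K^{-e}$ cut out a flag $X_0\supset Z_1\supset\dots\supset Z_{n-1}\ni z$. The curve $Z_{n-1}$ lies in $X^\circ$, and by Flenner's theorem \cite[7.1]{HL} the bundle $\cV$, and hence every $\cS^\lambda$, is semistable on it. Dividing and restricting successively, we attach to a section of $K^{-l}\otimes\cS^\lambda$ an exponent $\beta\in\mathbf N^n$ and a leading coefficient in the fibre $\cS^\lambda_z$. By semistability on the curve, $\beta/l$ lies in the simplex
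$$\Delta=\{\beta_i\ge0,\quad e(\beta_1+\dots+\beta_{n-1})+\beta_n/(e^{n-1}c_1^n)\le1\}.$$
This has volume $c_1^n/n!$, so it is the Okounkov body of $R$, and $l\Delta$ contains asymptotically $h_l$ lattice points.

Let $C_{\lambda,\beta}\subset\cS^\lambda_z$ be the space of leading coefficients of elements of $M_{2\iota l,\lambda}$ with exponent $\beta$. The dimensions of these spaces add up to $m(2\iota l,\lambda)$. So by (\ref{mult}), for $\lambda\le\sigma l$,
\begin{equation}\label{full}
\hbox{\it the mean codimension of $C_{\lambda,\beta}$, over $\beta\in l\Delta$, is $o(1)(\lambda+1)$.}
\end{equation}
In particular $M_{2\iota l,\sigma l}$ spans more than three quarters of the generic fibre of $\cS^{\sigma l}$. A non-trivial element of $G$ fixes a subspace of $S^\lambda$ of dimension at most $\lambda/2+1$, so $V$ defines a birational map of $P$.

For a linearly bounded multiplicative filtration $F$, write $F(s)$ for the value of an element, and define $S(V;F)$ as for a valuation.

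\begin{prp}\label{compare}
If $F$ is a $G$-invariant filtration of $V$ with non-negative values, then $S(V;F)\le(1+o(1))S(R;F)$, uniformly in $F$.
\end{prp}
\begin{prf}
By \cite{BC}, the limiting distribution of $F/l$ on $R$ is that of a concave function $\phi\ge0$ on $\Delta$, and an element of $R_l$ with exponent $\beta$ has value at most $l\phi(\beta/l)$.

Since $F$ is invariant, it comes from filtrations of the spaces $M_{2\iota l,\lambda}$. Choose bases of these adapted both to $F$ and to the exponent. On the basis elements with a given exponent $\beta$, the Gram matrix of leading coefficients has corank at most the codimension of $C_{\lambda,\beta}$. Take a nonsingular principal submatrix of maximal size, and call the corresponding elements $s_i$ {\it paired}. A non-zero term in its determinant gives a permutation $i\mapsto i'$ such that every $(s_i,s_{i'})$ has exponent $2\beta$. Hence
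$$F(s_i)+F(s_{i'})\le2l\phi(\beta/l),$$
and the values of the paired elements add up to at most $(\lambda+1)l\phi(\beta/l)$. Summing over $\beta$ and $\lambda$, these elements contribute at most $(1+o(1))S(R;F)$ to $S(V;F)$.

By (\ref{full}) the unpaired elements form a proportion $o(1)$ of the basis. The distribution of $F/l$ on $V$ is also that of a non-negative concave function on a convex body, so by Berwald's inequality its second moment is at most $2S(V;F)^2$. By Cauchy--Schwarz the unpaired elements contribute $o(1)S(V;F)$.
\end{prf}

\subsection{Invariant valuations}\label{val}

Let $w$ be a $G$-invariant divisorial valuation on $\cP$ or on $P$. Its restriction $v$ to the function field $\mathbf K$ of the base is divisorial or trivial. The following description goes back to Luna and Vust \cite{LV}.

After a finite extension of $\mathbf K$ we may pass to unimodular frames; an extension of $w$ remains invariant because the group is connected. A unimodular basis $x,y$ of $\cV\otimes L^{-1/2}$ has components satisfying $x_1y_2-x_2y_1=1$. After a further finite extension, the basis can be chosen so that $w$ is monomial on $\mathbf K(x_1/y_1)$. Invariance under the torus makes it monomial in $x_1,y_1$. Invariance under $x_2\mapsto x_2+\tau x_1$ then makes it monomial in $x_1,y_1,x_2$. Write
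$$w(x_i)=b-c,\qquad w(y_i)=-b-c.$$
The determinant relation gives $c\ge0$. Every component of $\sum f_ix^iy^{\lambda-i}$ has value
$$\min_i\,(v(f_i)+b(2i-\lambda))-c\lambda.$$
We draw two conclusions:
\begin{itemize}
\item the function $w'=w+c\lambda$ on isotypic components is again a multiplicative filtration, since the Clebsch--Gordan maps preserve weights;
\item the invariant volume form $dx_1dy_1dx_2/x_1$ has logarithmic order $-2c$.
\end{itemize}
We measure sections of $K^{-l}$ against a local generator on the base at the centre of $v$. The log discrepancy of $w$ with respect to the volume form $s^{-1/l}$ is then
\begin{equation}\label{disc}
a(v)-2c-w(s)/l.
\end{equation}
On the total space we allow a simple pole along $t=0$, so there $a(v)$ refers to the plt pair $(\cX,X_0)$.

\section{The variety of frames}

For $t\ne0$ the bundle $\cP$ is compactified by the intersection of quadrics $\PP(Y_{A_t})$, with boundary of codimension at least two. We now compactify the central fibre.

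\begin{prp}\label{frames}
The bundle $P$ is $G$-equivariantly birational to a Fano variety $\hat X$ with $V_l\subset H^0(\hat X,K^{-l})$.
\end{prp}
\begin{prf}
Fix a large $l$, put $\lambda=\sigma l$, and let $\mathcal M$ be the lattice of sections on the total space which reduces to $M_{2\iota l,\lambda}$. Let $R'\subset R_{2l}$ be spanned by the inner products of elements of $M_{2\iota l,\lambda}$. By (\ref{full}), $C_{\lambda,\beta}$ contains a non-null vector for at least three quarters of the $\beta$, and for these $2\beta$ is an exponent of $R'$. The convex hull of these points $\beta/l$ has at least half the volume of $\Delta$. Hence every divisorial valuation $v$ over $X_0$ satisfies
$$v(R')/2l\le2S(v)<3a(v).$$
By inversion of adjunction, $(\cX,X_0)$ remains plt when we add the linear system of inner products from $\mathcal M$ with coefficient $1/6l$.

Now let $w$ be an invariant valuation on $\cP$, with $v,c,w'$ as in Section \ref{val}, and put $\gamma=\min w'(\mathcal M)/l$. All inner products from $\mathcal M$ have $v\ge2\gamma l$, so $\gamma\le3a(v)$.

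Consider the anticanonical $\Q$-linear system formed by $\mathcal M\otimes S^\lambda$ with coefficient $3/\sigma l$, together with the free system $|K_\cX^{-l}|$ with coefficient $(1-3/\sigma)/l$. By (\ref{disc}), the log discrepancy of $w$ with respect to it is
$$a(v)-2c-\frac3\sigma(\gamma-c\sigma)\ \ge\ \left(1-\frac9\sigma\right)a(v)+c.$$
This is positive unless $c=0$ and $v$ is either trivial or a multiple of $\ord_{X_0}$. In that case suppose that $w$ is not a multiple of $\ord_P$. Then we may take $b>0$, with $x,y$ a basis of the lattice defined by $\cV$ if $v$ is non-trivial. A section with $w'\ge0$ has $v(f_i)>0$ for $i<\lambda/2$, so the reductions of such sections span at most $\lambda/2+1$ dimensions of the generic fibre. By Section \ref{lead} those of $\mathcal M$ span more. So $\gamma<0$, and the log discrepancy is again positive.

Take a smooth equivariant projective model of $\cP$ over $T$ which contains $P$ as a divisor, dominates the family $\PP(Y_{A_t})$ for $t\ne0$, and is a log resolution of the system. The fixed and exceptional divisors are invariant. So a general member gives a normal crossing divisor $D\sim_\Q-K$ in which $P$ has coefficient $1$ and every other coefficient is less than $1$.

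Call a divisor {\it superfluous} if it is a component of the central fibre other than $P$, or is horizontal and exceptional over $\PP(Y_{A_t})$. Only these can have negative coefficients. Strictly increase their coefficients to numbers in $(0,1)$. The new boundary $D'$ is plt and big over $T$, and $K+D'$ is $\Q$-linearly equivalent to an effective divisor supported exactly on the superfluous divisors. By \cite{BCHM} the pair has a good minimal model over $T$, and only superfluous divisors are contracted. All of them are contracted: the horizontal ones because they are exceptional, and then the vertical ones by Zariski's lemma.

The resulting model is of Fano type over $T$. Its anticanonical model is a plt family with general fibre $\PP(Y_{A_t})$ and central fibre $\hat X$ birational to $P$, so $\hat X$ is Fano. This family is Proj of the ring of anticanonical sections regular along $P$. Hence $G$ acts on it, and $V_l\subset H^0(\hat X,K^{-l})$.
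\end{prf}

\begin{prp}\label{almost}
Every divisorial valuation $w$ over $\hat X$, with log discrepancy $\hat a(w)$, satisfies $S(V;w)\le(1+o(1))\hat a(w)$.
\end{prp}
\begin{prf}
By (C) we may suppose that $w$ is invariant. By (\ref{disc}), the order of $s\in V_l$ as a section on $\hat X$ is $w(s)+\mu l$, where $\mu=\hat a(w)-a(v)+2c$. This order is non-negative, and taking $s\in R_l$ shows that $\mu\ge0$.

Apply Proposition \ref{compare} to $F=w'+\mu l$. By (\ref{mult}) the mean of $\lambda/l$ on $V_l$ is $3\sigma/4+o(1)>3$. Using (\ref{hyp}),
$$S(V;w)+3c\le(1+o(1))(S(v)+\mu)\le(1+o(1))(\hat a(w)+2c),$$
and the terms in $c$ can be dropped.
\end{prf}

\section{Relations}

A subspace of $W^*$ of dimension $r$ gives $2r$ linearly independent functions on the frame bundle of $X^\circ$. We first show that there are no relations between a small number of them. This is an algebraic version of the Lichnerowicz obstruction of \cite{GMSY}. It uses valuations which are not $G$-invariant, and this is why $\hat X$ was needed.

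\begin{prp}\label{indep}
If $r\le r_0$, these $2r$ functions are algebraically independent.
\end{prp}
\begin{prf}
Otherwise they map $P$ rationally onto a proper subvariety of $\PP^{2r-1}$, of dimension $q$ say, which lies in no hyperplane. At a general point of it choose local coordinates $z_i=f_i/f_0$, where the $f_i$ are linear forms. There is also a linear form $f$ which vanishes to order at least two there. We choose the $z_i$ so that its lowest order term contains a power of $z_1$.

Let $Z\subset P$ be a component of the fibre and $w$ the order of vanishing along $Z$, so that $\hat a(w)=q$. Refine $w$ to a valuation $\nu=(\nu_1,\dots,\nu_q)$, with $\sum\nu_i=w$, by taking the lexicographically greatest monomial in the lowest order term. Then $\nu_i(f_i)=1$ and $\nu_1(f)\ge2$.

For any linear form $g$, the space $V_l$ contains
$$g^j\cdot\bigoplus_{\lambda\le\sigma l-j}M_{2\iota l-j,\lambda}\otimes S^\lambda.$$
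By (\ref{mult}), this subspace has relative dimension $(1-\tau/\sigma)^3\exp(-\tau)+o(1)$, where $\tau=j/l$. So in a basis of $V_l$ adapted to $\nu$, at least this proportion of the elements have $\nu_i\ge j\nu_i(g)$. Integrating over $0\le\tau\le\sigma$, the mean of $\nu_i/l$ is at least $(1-3/\sigma-o(1))\nu_i(g)$. Take $g=f$ for $i=1$ and $g=f_i$ otherwise. With Proposition \ref{almost} we get
$$(q+1)(1-3/\sigma)\le q+o(1).$$
This is false, since $q+1\le2r_0=\sigma/4$.
\end{prf}

The remaining relations are counted by degrees, normalized as in (D). The slope of $\cV$ is
$$u=\frac{n+1}{2\iota}=1+\frac{k-3}{2\iota}.$$
The cotangent bundle of the frame bundle descends to a bundle $\hat J$ on $X^\circ$, which is an extension
$$0\to J\to\hat J\to\End_0\cV\to0.$$
For a subspace $H\subset W^*$, the differentials of the corresponding functions give a homomorphism $H\otimes\cV^*\to\hat J$. Let $\cN_H$ be its kernel. The rank of $\cN_H$ is the codimension of the image of the frame bundle in $H^*\oplus H^*$.

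\begin{prp}\label{count}
The rank of $\cN_{W^*}$ is at most $k$.
\end{prp}
\begin{prf}
Adding one dimension to $H$ raises the rank of $\cN_H$ by at most two. So if the statement fails, there is an $H$ with $\rho=\rk\cN_H\in\{k+1,k+2\}$. Let $r=\dim H$.

The image of $H\otimes\cV^*$ meets $J$ in a sheaf of rank at least $2r-\rho-3$. Its projection to the semistable bundle $\End_0\cV$ has degree at most zero. By (D) the image has degree at most $-\delta(2r-\rho-3)$, and hence
\begin{equation}\label{upper}
-\deg\cN_H\le2r(u-\delta)+\rho+3\le\rho+k+\frac14.
\end{equation}

For a bound in the other direction, let $\cN'\subset\cN_H$ be the maximal destabilizing subsheaf, and let $H'$ be the smallest subspace with $\cN'\subset H'\otimes\cV^*$. By Proposition \ref{indep}, $r'=\dim H'>r_0$. The sheaf $\mathcal B=(\cN')^*\otimes\cV^*$ is semistable, has rank at most $2(k+2)$, and by the minimality of $H'$ has an $r'$-dimensional space of sections. Filter the trivial bundle with this fibre by order of vanishing at the variable point. The $j$th quotient embeds in $\mathcal B\otimes S^j\Omega$, so by (D) and the tensor product theorem its slope is at most $\mu(\mathcal B)-j\delta$. The degrees of the quotients add up to zero, and therefore
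$$\mu(\mathcal B)\ge\delta\left(1-\frac{2(k+2)}{r_0}\right).$$
It follows that
$$-\deg\cN_H\ge-\rho\,\mu(\cN')=\rho\,(u+\mu(\mathcal B))\ge2\rho-\frac12.$$
With (\ref{upper}) this gives $\rho\le k+3/4$, a contradiction.
\end{prf}

We can now identify $X_0$. A form of rank $r$ in $A_0$ is a relation between the components of $r$ sections, so $r>r_0$ by Proposition \ref{indep}. By Proposition \ref{rank}, $Y_{A_0}$ is a reduced irreducible complete intersection of codimension $k$. By Proposition \ref{count} the frame bundle of $X^\circ$ dominates it, so $\C[Y_{A_0}]\to B$ is injective. The two algebras have the same Hilbert function, and hence are isomorphic. Applying Nakayama's lemma and taking invariants, we obtain:

\begin{thm}\label{linear}
Let $\cX\to T$ be a degeneration of smooth linear sections to a Fano variety with $\delta(X_0)\ge1-1/(10N)$. Then there is a rational map $g:T\to GL(W)$ such that, near $0$, $\cX$ is the family of linear sections defined by $g(t)A_t$ and its limit $A_0$.
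\end{thm}

\section{The two kinds of stability}

Consider the open subset of $G(k,\Lambda^2W^*)$ on which $X_A$ has dimension $n$. By Proposition \ref{rank} its complement has codimension at least two, so the CM line bundle there is a multiple of the Pl\"ucker bundle, with its unique $SL(W)$-linearization. As in \cite{PT}, the multiple is positive. Indeed, over a curve of Pl\"ucker degree $e$ with fibre class $f$, the total space has class $L^k+efL^{k-1}$ and relative anticanonical class $\iota L-ef$. The CM degree is therefore
$$-(\iota L-ef)^{n+1}(L^k+efL^{k-1})=(N-3)\,\iota^ne\deg G(2,W).$$

So let $I$ be an invariant polynomial in the Pl\"ucker coordinates which is non-zero at the general member of a family $A_t$. If we replace $A_t$ by $g(t)A_t$ near $0$, the CM degree changes by a positive multiple of the change in the order of vanishing of $I$ at $0$. Such invariants exist for general $A$. For a sum of $2\times2$ blocks has as its Pfaffian a product of $d$ general linear forms, and this is a stable hypersurface in $\PP^{k-1}$.

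\begin{thm}\label{main}
For each $k\ge3$ there is a $d_0(k)$ such that the following holds when $\dim W=2d$ and $d\ge d_0(k)$. For a $k$-dimensional subspace $A\subset\Lambda^2W^*$,
\begin{itemize}
\item $X_A$ is K-semistable if and only if $A$ is semistable;
\item $X_A$ is K-polystable, that is K\"ahler--Einstein, if and only if $A$ is polystable.
\end{itemize}
Every K-semistable Fano degeneration of smooth linear sections is one of the $X_A$.
\end{thm}
\begin{prf}
The last statement is contained in Theorem \ref{linear}. We prove the others in five steps.

\noindent (i) {\it The general $X_A$ is K-semistable.} For general $A$, the variety is smooth, some invariant $I$ is non-zero at $A$, and $\delta(X_A)\ge1-1/(10N)$ by Proposition \ref{start}. If $\delta(X_A)<1$, then Theorem \ref{linear} applies to the test configuration in (B), which is therefore a family of linear sections $g(t)A$. Comparing it with the constant family, we see that its Futaki invariant is a positive multiple of the order of vanishing of $I$ at $0$. This cannot be negative.

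\noindent (ii) {\it If $X_A$ is K-semistable then $A$ is semistable.} Take a general curve through $A$. After a base change, its general member also has a semistable limit $A'$, and $X_{A'}$ is Fano by Proposition \ref{rank}. Choose $I$ with $I(A')\ne0$. By (E), $I(A)\ne0$.

\noindent (iii) {\it If $X_A$ is K-polystable then $A$ is polystable.} A one-parameter subgroup takes $A$ to a polystable limit $A'$. The resulting test configuration has zero Futaki invariant, so it is a product. The Koszul complex and Bott's theorem give $H^1(X_{A'},\End\cV)=0$. So there is an isomorphism $X_A\cong X_{A'}$ which preserves $\cV$. The same calculation shows that $H^0(\cV)=W^*$ on both varieties, and that the system of forms is the kernel of $\Lambda^2H^0(\cV)\to H^0(L)$. Hence $A$ lies in the orbit of $A'$.

\noindent (iv) {\it If $A$ is polystable then $X_A$ is K-polystable.} Take a general curve through $A$. By (i) and (A), after a base change the family has a K-polystable limit. By Theorem \ref{linear} this is $X_{A'}$, where $A'=\lim g(t)A_t$, and by (iii) $A'$ is polystable. The GIT quotient is separated, so $A'$ lies in the orbit of $A$.

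\noindent (v) {\it If $A$ is semistable then $X_A$ is K-semistable.} The closure of its orbit contains a polystable point, so this follows from (iv) and (A).
\end{prf}

\begin{rmk}
The subspaces $A$ for which $X_A$ is not smooth form one of the associated hypersurfaces of the Grassmannian \cite[Chapter 3]{GKZ}, whose equation is an invariant. So for $d\ge d_0(k)$ every smooth linear section is K-semistable.
\end{rmk}

\section{The bundle on the Pfaffian curve}

Now let $k=3$, and suppose that the Pfaffian of the net $\omega$ defines a smooth curve $C\subset\PP^2$, of degree $d$ and genus $g$. The bundle $E$ is defined by
$$0\to W\otimes\cO(-2)\stackrel{\omega}{\to}W^*\otimes\cO(-1)\to E\to0.$$
It is semistable, with $\Lambda^2E\cong K_C$, $H^0(C,E)=0$ and $W^*=H^0(C,E(1))$; see \cite{Bea},\cite{Hit}. It determines the net up to equivalence, because isomorphisms lift to minimal resolutions and the skew pairing on $E$ is unique up to scale.

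\begin{thm}\label{bundle}
Let $C$ be smooth and $d\ge d_0(3)$. Then the isotropic planes of the net form a smooth K-semistable Fano variety of dimension $4d-7$. It has a K\"ahler--Einstein metric if and only if $E$ is polystable.
\end{thm}
\begin{prf}
A singular point would be a plane which is the kernel of some $\omega_x$ and is isotropic for the whole net. But the restriction of the net to this kernel is the derivative of the Pfaffian at $x$, which is non-zero. The discriminant of $C$ is a non-vanishing invariant, so the net is semistable. By Theorem \ref{main} it remains to show that its $SL(W)\times SL(3,\C)$-orbit is closed exactly when $E$ is polystable.

Since $C$ is a stable plane curve, a one-parameter subgroup under which $\omega$ has a limit $\omega'$ lies in $SL(W)$. The limit has the same Pfaffian, and the subgroup acts on its cokernel $E'$. If the subgroup is non-trivial, it splits $E'$ into two line bundles with no cohomology, and so splits $W^*$ into two weight spaces of dimension $d$. Then $\omega$ is block triangular, and $E$ is an extension of one of these line bundles by the other. If $E$ is polystable it follows that $E\cong E'$, so $\omega'$ is equivalent to $\omega$ and the orbit is closed.

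Conversely, let $M\subset E$ be a line subbundle of degree $g-1$. It has no cohomology, so it has a linear resolution. This is a subcomplex of the resolution of $E$, with $d$-dimensional terms $U\subset W$ and $U'\subset W^*$. The annihilators of $U'$ and $U$ form the subcomplex which resolves the orthogonal bundle of $M$, and this is $M$ itself. So $U'$ is the annihilator of $U$, and $U$ is isotropic. The one-parameter subgroup with opposite weights on $U$ and on a complement then gives a limit with cokernel $M\oplus E/M$. If the orbit is closed, $E$ is therefore a direct sum.
\end{prf}

\section{Further remarks}

\noindent 1. On any smooth plane curve, take a line bundle $M$ of degree $g-1$ with no sections, and a non-trivial extension of $K_CM^{-1}$ by $M$. By \cite{Bea} this comes from a net. So for each $d\ge d_0(3)$ we have Fano manifolds of Picard number one and index $2d-3$ which, like Tian's threefolds, have no K\"ahler--Einstein metric but are arbitrarily small deformations of manifolds that do.

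\noindent 2. By the theorem of Narasimhan and Seshadri, Theorem \ref{bundle} says that the Einstein equation on $X$ is solvable exactly when $E$ has a projectively flat unitary connection. It applies in particular to the nets which Hitchin attaches to smooth harmonic curves of large degree. We know of no direct construction of the metric from the connection.

\noindent 3. We have not estimated $d_0(k)$. If Theorem \ref{bundle} holds for $d=3$, then of the three cases in \cite{Hit} it is precisely the non-trivial extension which fails to be K\"ahler--Einstein. We have not proved this, nor treated isotropic subspaces of dimension three, where Donaldson's original question lies.

\end{document}
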